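# Non-persistence of periodic solutions to quasi-linear Klein–Gordon equations in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth quasi-linear Hamiltonian perturbation of the cubic Klein–Gordon equation on $\mathbb T^d$, $d\ge2$, for which the frequencies of small periodic solutions have density zero at the lowest linear frequency. The perturbation vanishes to infinite order at the origin. Thus KAM theory for quasi-linear wave equations does not extend, in general, beyond one space dimension. For the forced linear equation, we find nearly constant wave speeds for which both reducibility and existence fail at every frequency in a prescribed interval.

**Contents**

1. Introduction and statement of the Theorem
2. The amplifying wave speeds
3. Construction of quasimodes – the forced equation
4. The first step – locating the small solutions
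5. The $\omega$ estimates
6. Proof of the Theorem

## 1. Introduction and statement of the Theorem

We study real solutions to the quasi-linear Klein–Gordon equation on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$:
$$u_{tt}-\Delta u+mu+u^3+\mathcal N(u)=0,\tag{1.1}$$
$$\mathcal N(u)=-\operatorname{div}(A\nabla u)+\tfrac12A_u|\nabla u|^2-\tfrac12\partial_t\big(A_v|\nabla u|^2\big)+F_u-\partial_tF_v .$$
Here $A(x,u,v)$ and $F(x,u,v)$ are smooth functions, evaluated at $v=u_t$. This is the Euler–Lagrange equation of the density
$$\tfrac12u_t^2-\tfrac12(1+A)|\nabla u|^2-\tfrac m2u^2-\tfrac14u^4-F,$$
so it is hyperbolic and Hamiltonian for small $A$, $F$ and $u$.

When $A=F=0$, the solutions independent of $x$ satisfy the Duffing equation
$$\ddot q+mq+q^3=0.\tag{1.2}$$
They form a family of periodic orbits, one for each frequency $\omega>\sqrt m$. We assume that $m>0$ is Diophantine: for some $\gamma>0$ and some integer $\tau\ge1$,
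$$|ml-n|\ge\gamma|l|^{-\tau},\qquad l,n\in\mathbb Z,\ l\ne0.\tag{1.3}$$
This holds for almost all $m$, and for $m=\sqrt2$. The family is then non-resonant, and its frequency varies non-degenerately with the amplitude. Under such conditions, KAM-type theorems assert that periodic solutions survive higher order perturbations for a set of $\omega$ of density one to the right of $\sqrt m$. We show that for (1.1) the density can be zero.

### 1.1 Statement of the Theorem

**Theorem.** *Let $d\ge2$, let $m$ satisfy (1.3), and put $S=100(2\tau+d+3)$. There exist $\delta>0$ and $A,F\in C_c^\infty(\mathbb T^d\times\mathbb R^2)$, even in $v$ and vanishing to infinite order at $u=v=0$, with the following property. Let $\Omega$ be the set of $\omega>0$ for which (1.1) has a solution*
$$u(t,x)=U(\omega t,x),\qquad 0<\|U\|_{H^S(\mathbb T^{1+d})}\le\delta .$$
*Then*
$$\operatorname{meas}\big(\Omega\cap[\sqrt m-\varepsilon,\sqrt m+\varepsilon]\big)=O(\varepsilon^2),\qquad\varepsilon\to0 .$$
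*Moreover, $A$ and $F$ may be taken arbitrarily small in $C^\infty$.*

*Remark.* The equation is reversible, and it has the same Taylor series at the origin as the cubic equation. So no non-degeneracy condition on Taylor coefficients distinguishes the two. The Theorem concerns all small periodic solutions with frequency near $\sqrt m$, without any stability hypothesis. It makes no assertion about tori with several frequencies, or about analytic or translation invariant nonlinearities.

### 1.2 About the forced equation

The obstruction is already present for the linear equation
$$u_{tt}-\operatorname{div}\big(a(\omega t,x_1,x_2)\nabla u\big)+mu=f(\omega t,x),\qquad x\in\mathbb T^d.\tag{1.4}$$
In this case there are no exceptional frequencies.

**Theorem′.** *Let $d\ge2$, $m\in\mathbb R$, and let $I\subset(0,\infty)$ be a compact interval. There is an open set $\mathcal A(I)\subset C^\infty(\mathbb T\times\mathbb T^2)$ of positive functions, having the constant $1$ in its closure, such that the following holds for $a\in\mathcal A(I)$.*

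*(i) For every $\omega\in I$ and $s\ge1$, the period map of (1.4) with $f=0$ has spectral radius greater than one on $H^s\times H^{s-1}$.*

*(ii) There is a residual set of $f\in C^\infty(\mathbb T^{1+d})$ such that, for every $\omega\in I$, every solution with data in $H^1\times L^2$ is unbounded in $H^1\times L^2$ for $t\ge0$. In particular, there is no periodic or quasi-periodic solution of finite energy.*

The coefficient $a$ may be chosen even in $t$ and even in $x$. By openness, it may also be a trigonometric polynomial.

### 1.3 Some background

For semilinear wave equations, Cantor families of periodic solutions were obtained by Craig and Wayne [CW] in one dimension and by Bourgain [Bo] on $\mathbb T^d$. For results of asymptotically full measure in any dimension, see [GP], [BB1], [BB2].

KAM theory for quasi-linear equations in one dimension was developed by Baldi, Berti and Montalto [BBM]. For the Klein–Gordon equation on the circle, Berti, Feola, Procesi and Terracina [BFPT] proved reducibility under small parity preserving and reversible perturbations of order two, for most frequencies. Theorem′(i) shows that the corresponding statement is false for $d\ge2$. Xue [X] recently constructed periodic and quasi-periodic solutions of autonomous reversible quasi-linear Klein–Gordon equations on an interval. His coefficients are $C^\infty$, his hypothesis involves only the quadratic and cubic terms, and the admissible amplitudes have density one.

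In higher dimensions there are quasi-linear results for equations with special structure, such as the Kirchhoff equation [Ba], traveling gravity water waves [FMT], and translation invariant Schrödinger equations [YY]. The general problem is described as widely open in [FMT]. The Theorem answers it negatively for smooth wave equations.

Amplification of waves along periodic rays is well known; see [LP] for resonant cavities and [CR] for time-periodic metrics. Related results concern Lorentzian 2-tori [CL] and resonant transport equations [RR]. What is new here is that an arbitrarily small perturbation can be resonant at all frequencies in an interval, and that this obstructs the nonlinear problem.

### 1.4 Comparison with one dimension

In one dimension the rays of (1.4) define circle maps. Amplification occurs in the Arnold tongues of these maps, which have small total measure when $a$ is close to $1$.

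In two dimensions a nearly flat metric can have a separatrix. Near it, arbitrarily many closed geodesics of different lengths pass once through a fixed small region. We modulate the wave speed in that region. Each geodesic then carries a circle map whose tongues occupy a fixed proportion of the frequencies, and finitely many of these families of tongues cover $I$. A much smaller static perturbation makes the locked rays attracting or repelling in the transverse directions too.

Waiting near a hyperbolic geodesic in order to adjust a phase is familiar from Mather's acceleration problem, cf. [BT]. Here we need open sets of accelerated rays, and therefore sinks and sources.

### 1.5 Organization of the paper

The rays are constructed in sect. 2. In sect. 3, a ray going from a source to a sink yields approximate elements of the cokernel, and Theorem′ follows. In sect. 4 we show that small periodic solutions of (1.1) are close to the Duffing orbits. In sect. 5 we choose $A$ and prove a weak stability estimate for the linearized operator. In sect. 6 we choose $F$ and conclude.

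### Notations

- $\|\cdot\|_s$ is the $H^s$ norm on the torus on which the function is defined.
- $\varphi=\omega t$ and $T=2\pi/\omega$. Functions of $\varphi\in\mathbb T$ are identified with $T$-periodic functions of $t$.
- $(l,k)\in\mathbb Z\times\mathbb Z^d$ are the Fourier indices dual to $(\varphi,x)$.
- Auxiliary letters are local to the section in which they are introduced.

## 2. The amplifying wave speeds

### 2.1 The definition

Let $a\in C^\infty(\mathbb T\times\mathbb T^2)$ be positive. The rays are the trajectories of the Hamiltonian
$$h(t,x,\xi)=\sqrt{a(\omega t,x)}\,|\xi| .$$
Let $\Phi$ be their flow from time $0$ to time $T$. It commutes with dilations in $\xi$, so it acts on the cosphere bundle $S^*\mathbb T^2$. On a periodic orbit of period $n$ in $S^*\mathbb T^2$, we have $\Phi^n(x,\xi)=(x,g\xi)$ for some $g>0$, which we call the *gain*.

**Definition.** The function $a$ is *amplifying* at $\omega$ if there are periodic orbits $\mathcal O_\pm$ and a point $z_0$ in $S^*\mathbb T^2$ such that:

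(i) $\mathcal O_+$ is a hyperbolic sink with gain greater than $1$;

(ii) $\mathcal O_-$ is a hyperbolic source with gain less than $1$;

(iii) $\Phi^nz_0\to\mathcal O_\pm$ as $n\to\pm\infty$, and the closure of this orbit lies in $\{\xi_1>0\}$.

Let $\mathcal A(I)$ be the set of $a$ which are amplifying at every $\omega\in I$. Conditions (i–iii) are open in $(a,\omega)$, so $\mathcal A(I)$ is open when $I$ is compact.

**Proposition 2.1.** *Let $I\subset(0,\infty)$ be a compact interval. Every $C^\infty$ neighborhood of $1$ contains an element of $\mathcal A(I)$ which is even in $\varphi$ and even in $x$.*

We write $a=n^{-2}$. The parameters below are chosen in the order $(\epsilon,\lambda),\ \ell,\ \mu,\ M,\ J$.

### 2.2 Long closed geodesics

Consider the two strips $|x_2-\pi/4|\le\pi/8$ and $|x_2-3\pi/4|\le\pi/8$. In either strip, let $y=x_1$ and let $z$ be the coordinate $x_2$ measured from the center. Choose a smooth even function $n_0(x_2)$ such that
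$$n_0^2=\lambda^2+\epsilon^2\cos^24z,\qquad|z|\le\pi/8 .$$
Here $\lambda=1$ in the first strip, and $\lambda\in(1,2)$ is irrational in the second. Taking $\epsilon$ and $\lambda-1$ small, we may assume that $n_0$ is as close to $1$ as we wish. All the constructions below are made in both strips.

Put $p=\xi_1/h$ and $\zeta=\sqrt{n^2-p^2}$. Along an ascending ray, Hamilton's equations become
$$\frac{dy}{dz}=\frac p\zeta,\qquad\frac{dt}{dz}=\frac{n^2}\zeta,\qquad\frac{dp}{dz}=\frac{n(n_y+pn_t)}\zeta.\tag{2.1}$$

For $n=n_0$, the quantity $p$ is conserved. If $p$ is slightly larger than $\lambda$, the ray oscillates inside the strip. During one oscillation, $y$ and $t$ increase by
$$X(p)=\oint\frac p\zeta|dz|=\frac p\epsilon\,\mathbf K\Big(\sqrt{1-\tfrac{p^2-\lambda^2}{\epsilon^2}}\Big),\qquad \mathcal T(p)=pX(p)+\oint\zeta\,|dz|,$$
where $\mathbf K$ is the complete elliptic integral of the first kind. As $\rho\uparrow1$, we have $\mathbf K(\rho)\sim-\frac12\log(1-\rho^2)$ and $\mathbf K'(\rho)\sim(1-\rho^2)^{-1}$. Hence $X\to\infty$ and $X'\to-\infty$ as $p\downarrow\lambda$. Also $\oint\zeta|dz|\to\epsilon$.

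For large integers $j$, define $p_j$ near $\lambda$ by $X(p_j)=2\pi j$. Then $p_j-\lambda$ is exponentially small in $j$, so
$$\mathcal T_j:=\mathcal T(p_j)=2\pi\lambda j+\epsilon+o(1),\qquad X'(p_j)\to-\infty.\tag{2.2}$$
Every ray in the strip with $p=p_j$ closes after one oscillation. If $j$ is odd and the ray crosses $z=0$ upward at $y$, it crosses downward at $y+\pi$.

### 2.3 Covering by tongues

Fix $0<\ell<1/10$ with $\ell\max I\le1$. Choose $\beta\in C_c^\infty(3\ell/2,5\ell/2)$ with $\beta\ge0$ and $\int\beta=1$. For the equation
$$\frac{ds}{dr}=\mu\beta(r)\cos\omega(s+r),\tag{2.3}$$
let $k_\omega$ map the value of $s$ before $\operatorname{supp}\beta$ to its value afterwards. It is a diffeomorphism of $\mathbb R/T\mathbb Z$. Uniformly for $\omega\in I$,
$$k_\omega(s)=s+\mu\operatorname{Re}\big(\hat\beta e^{i\omega s}\big)+O_{C^1}(\mu^2),\qquad\hat\beta=\int\beta(r)e^{i\omega r}dr,\quad|\hat\beta|\ge\tfrac12.\tag{2.4}$$

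**Lemma 2.2.** *For each small $\mu>0$ there is $M$ with the following property. For all large odd $J$ and every $\omega\in I$, there are a strip and an index $j\in\{J+2,J+4,\dots,J+2M\}$ such that the circle map $k_\omega+\mathcal T_j$ has exactly two fixed points. Its derivative is less than $1$ at one of them and greater than $1$ at the other.*

*Proof.* By (2.4), it suffices to have $\operatorname{dist}(\mathcal T_j,T\mathbb Z)<\mu/4$.

Given $\omega$, the number $4\pi\lambda/T=2\lambda\omega$ is irrational for at least one strip. So for some $M$, every point of $\mathbb R/T\mathbb Z$ is at distance less than $\mu/8$ from $\{4\pi\lambda i:1\le i\le M\}$. This condition is open in $\omega$. By compactness, one $M$ serves for all of $I$.

By (2.2), the numbers $\mathcal T_{J+2i}$ form a translate of this set, up to $o(1)$ as $J\to\infty$. $\square$

### 2.4 Proof of Proposition 2.1

**The coefficient.** Put $p_\infty=\lambda$ and $\zeta_j=\sqrt{n_0^2-p_j^2}$. Define $z_*\in(0,\pi/8)$ by $\int_0^{z_*}n_0^2/\zeta_\infty\,dz=4\ell$. For $j$ large or infinite, define on $|z|\le z_*$, $|y|<1$,
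$$Y_j=y-\int_0^z\frac{p_j}{\zeta_j},\qquad r_j=p_jy+\int_0^z\zeta_j=p_jY_j+\int_0^z\frac{n_0^2}{\zeta_j}.$$
The ascending rays with $p=p_j$ are the level curves of $Y_j$, and $|\nabla r_j|=n_0$. Moreover $Y_j\to Y_\infty$ and $r_j\to r_\infty$ in $C^\infty$, and $|y-Y_\infty|\le4\ell$.

Choose $\chi\in C_c^\infty(-\ell/2,\ell/2)$ equal to $1$ on $[-\ell/4,\ell/4]$. The function $\chi(Y_\infty)\beta(r_\infty)$ has compact support in $0<z<z_*$. Fix $\mu$ so small that
$$n_\infty=n_0\big(1+\mu\chi(Y_\infty)\beta(r_\infty)\cos\varphi\big)$$
is as close to $n_0$ as required. Let $M$ be given by Lemma 2.2.

Choose distinct points $y_1,\dots,y_M$ in $(-\ell/4,\ell/4)$. Let $\chi_i$ be cutoffs with disjoint supports in this interval, with $\chi_i=1$ near $y_i$. Choose $0\le\tilde\beta\in C_c^\infty(-z_*,0)$, not identically zero. For large odd $J$, put
$$j_i=J+2i,\qquad c_i=\int\frac{\tilde\beta}{\zeta_{j_i}}dz,\qquad\eta_i=-\frac2{c_iX'(p_{j_i})},$$
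$$r=r_\infty+\sum_i\chi_i(Y_\infty)(r_{j_i}-r_\infty).$$
Define
$$\begin{aligned}n&=n_0\big(1+\mu\chi(Y_\infty)\beta(r)\cos\varphi\big),&&0\le z\le z_*,\\ n^2&=n_0^2+\tilde\beta(z)\sum_i\eta_i\chi_i(Y_\infty)(Y_{j_i}-y_i)^2,&&-z_*\le z\le0.\end{aligned}\tag{2.5}$$
Set $n=n_0$ elsewhere in $0\le x_2\le\pi$, and extend $n$ evenly in $x$. By (2.2), $\eta_i\to0$. Hence $n\to n_\infty$ in $C^\infty$ in each strip as $J\to\infty$. It remains to show that $n^{-2}\in\mathcal A(I)$ for large $J$.

**The return map.** Fix $\omega\in I$, and take the strip and the index $j=j_i$ given by Lemma 2.2. Let $\Gamma$ be the closed geodesic of $n_0$ with $p=p_j$ and ascending arc $Y_j=y_i$. Its descending arc crosses $|z|\le z_*$ near $y=\pi$, so it misses both perturbations. For large $J$, we have $\chi=\chi_i=1$ and $r=r_j$ near the ascending arc.

The rays define a flow on $(\mathbb R/T\mathbb Z)\times S^*\mathbb T^2$. Use coordinates $(t,y,p)$ on the section $\{z=0,\ \xi_2>0\}$. Near the circle $\mathcal C=\{y=y_i,\ p=p_j\}$, the return map factors as
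$$\mathcal R=\mathcal L\circ\mathcal R_0\circ\mathcal K,\qquad\mathcal R_0(t,y,p)=(t+\mathcal T(p),y+X(p),p).$$
Here $\mathcal K$ is the true flow from $z=0$ to $z_*$, followed by the $n_0$-flow back to $z=0$. Similarly, $\mathcal L$ is the $n_0$-flow back to $-z_*$, followed by the true flow to $z=0$.

Since $h$ is homogeneous of degree one, these maps preserve the form $\xi_1dy-h\,dt=-h(dt-p\,dy)$. Each of them therefore multiplies $dt-p\,dy$ by $h_{\rm in}/h_{\rm out}$. It preserves the planes $dt=p\,dy$, and its determinant on them, in the coordinates $(dy,dp)$, is the same factor.

**The map $\mathcal K$.** Near the ascending arc, $h=|\xi|/\big(n_0(1+\mu\beta(r_j)\cos\omega t)\big)$. Differentiating $|\nabla r_j|=n_0$ shows that the set $\{\xi\in\mathbb R_+\nabla r_j\}$ is invariant. On it, rays follow the level curves of $Y_j$, with
$$dt/dr_j=1+\mu\beta(r_j)\cos\omega t .$$
Thus $s=t-r_j$ solves (2.3), and
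$$\mathcal K(t,y,p_j)=\big(p_jy+k_\omega(t-p_jy),\,y,\,p_j\big)\qquad\text{for $y$ near $y_i$}.\tag{2.6}$$
Let $\theta=k_\omega'(t-p_jy_i)=1+O(\mu)$. By (2.6), $h_{\rm in}/h_{\rm out}=\theta$, and $D\mathcal K$ fixes the vector $(p_j,1,0)$. Its matrix on the planes is therefore
$$\begin{pmatrix}1&b\\0&\theta\end{pmatrix}.$$
The entry $b$ is bounded uniformly in $J$ and $\omega$, because $n$ converges in $C^\infty$.

**The map $\mathcal L$.** The second perturbation in (2.5) is static and vanishes to second order on $\Gamma$. So $\mathcal L$ fixes $\mathcal C$ pointwise. Linearizing (2.1) along $\Gamma$ gives
$$(\delta y)'=n_0^2\zeta_j^{-3}\,\delta p,\qquad(\delta p)'=\eta_i\tilde\beta\zeta_j^{-1}\,\delta y .$$
The matrix of $D\mathcal L$ on the planes is thus $\mathrm{Id}+O(\eta_i)$, with lower left entry $c_i\eta_i+O(\eta_i^2)$.

**The multipliers.** It follows that $\mathcal R$ preserves $\mathcal C$, and is conjugate on it to $k_\omega+\mathcal T_j$. At either fixed point, the multiplier along $\mathcal C$ is $\theta$ and the gain is $1/\theta$. On the invariant plane $dt=p\,dy$, the determinant is $\theta$ and the trace is
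$$1+\theta+\big(c_i\eta_i+O(\eta_i^2)\big)\big(b+\theta X'(p_j)\big)+O(\eta_i)=1-\theta+o(1).$$
For small $\mu$ and large $J$, this has modulus less than $2\sqrt\theta$. The two transverse multipliers are then complex conjugate, of modulus $\sqrt\theta$.

So the fixed point with $\theta<1$ is a sink with gain greater than $1$, and the other is a source with gain less than $1$. Every remaining point of $\mathcal C$ goes from the source to the sink. All these rays lie over $\Gamma$ and have $\xi_1>0$. Since $\mathcal R$ and $\Phi$ are return maps of the same flow, conditions (i–iii) hold. $\square$

## 3. Construction of quasimodes – the forced equation

### 3.1 The quasimodes

Let $V_\omega(\varphi)$ be real and smooth in $(\omega,\varphi)$. On $T$-periodic functions on $\mathbb R\times\mathbb T^2$, consider the symmetric operator
$$L_\omega=\partial_t^2+P(t),\qquad P(t)=-\operatorname{div}\big(a(\omega t,\cdot)\nabla\big)+V_\omega(\omega t).$$

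**Proposition 3.1.** *Assume that $a$ is amplifying at $\omega_0$. There are a compact interval $I_0$ with $\omega_0$ in its interior, a constant $c_0>0$, and real functions*
$$g_N(x)=2b(x)\cos(N\xi_0\cdot x),$$
*with $b$ smooth and supported in a small disc, such that the following holds. For each integer $r\ge3$, each $N\ge1$ and each $\omega\in I_0$, there is a complex $T$-periodic function $\Psi$ satisfying*
$$\|\partial_t^i\Psi(t)\|_{-i}\le C\quad(0\le i\le3),\qquad\|\Psi(t)\|_{-r}+\|L_\omega\Psi(t)\|_0\le CN^{-r}.\tag{3.1}$$
*Moreover $Z(t)=\int\Psi(t,x)g_N(x)\,dx$ satisfies*
$$Z(0)=1+O(N^{-1}),\qquad Z''(0)=-c_0N^2+O(N),\qquad|Z^{(i)}(t)|\le CN^i\quad(i\le3).\tag{3.2}$$
*The constants may depend on $r$, but not on $N$, $\omega$ or $t$.*

We use the following standard facts on a compact manifold [T]. They hold uniformly for smooth compact families of operators.

- If $H(t)$ is a smooth family of classical first order pseudodifferential operators with real principal symbol, the propagator $E(t)$ of $\partial_t+iH(t)$ is bounded and invertible on every $H^s$.
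- (Egorov) If $Q$ is pseudodifferential, so is $E(t)^{-1}QE(t)$. Its principal symbol and microsupport are the pullbacks of those of $Q$ by the Hamiltonian flow.
- (Gårding) If $Q$ has order $2s$ and positive principal symbol, then $\operatorname{Re}\langle Q\psi,\psi\rangle\ge-C\|\psi\|_{s-1}^2$.

The contraction argument below is of the kind used in [FRS]. For the role of sources and sinks in forced wave problems, see [CS], [DZ].

*Proof.* **Reduction to first order.** There is a $T$-periodic family $H(t)$ with principal symbol $h$ such that
$$R:=H^2+i\dot H-P$$
is smoothing. Indeed, each term in the symbol of $H$ is found from the preceding ones by division by $2h$. Its propagator satisfies $L_\omega E(t)=-R(t)E(t)$. Write $E=E(T)$.

For $G=\frac12(H+H^*)$, a direct computation using $P=P^*$ gives
$$\dot G+iH^*G-iGH=-\tfrac i2(R-R^*).$$
Hence $(E^n)^*G(0)E^n-G(0)$ is smoothing for each $n\in\mathbb Z$. Modulo smoothing operators, we therefore have
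$$(E^n)^*QE^n=G(0)\,E^{-n}G(0)^{-1}QE^n,$$
where $G(0)^{-1}$ is a parametrix. Denote principal symbols by brackets and put $h_0=h(0,\cdot)$. By Egorov's theorem,
$$\big[(E^n)^*QE^n\big]=h_0\cdot\big([Q]/h_0\big)\circ\Phi^n.\tag{3.3}$$

**Trapping regions.** Write $z_0=(x_0,\xi_0)$. There are open sets $\Gamma_\pm\subset S^*\mathbb T^2$ with
$$\Phi^{\pm1}\big(\overline{\Gamma_\pm}\cup\{z_0\}\big)\subset\Gamma_\pm,$$
whose closures lie in the basins of $\mathcal O_\pm$ for $\Phi^{\pm1}$ and contain neither $(x_0,\xi_0)$ nor $(x_0,-\xi_0)$. To obtain $\Gamma_+$, take a small trapping neighborhood of $\mathcal O_+$. Then add small neighborhoods of the finitely many points $\Phi^nz_0$, $n\ge1$, outside it, choosing them in reverse order. The point $z_0$ is avoided because it is not periodic, and $(x_0,-\xi_0)$ is avoided by condition (iii). The set $\Gamma_-$ is obtained in the same way.

By the conditions on the gains, there is an integer $n_1$ such that
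$$h_0\circ\Phi^{\pm n_1}>16h_0,\qquad|\xi|\circ\Phi^{\pm n_1}>|\xi|\qquad\text{on }\Phi^{\mp1}\overline{\Gamma_\pm}.\tag{3.4}$$

Choose a real $b$ with $\|b\|_0=1$ and small support near $x_0$. Put $\Sigma=\operatorname{supp}b\times\{\xi_0\}$. Choose operators $B_\pm$ of order zero, with $|[B_\pm]|\le1$ and microsupport in $\Gamma_\pm$, which are microlocally the identity near $\Phi^{\pm1}(\overline{\Gamma_\pm}\cup\Sigma)$. All these properties persist for $\omega$ in a small interval $I_0$.

Let $\psi=be^{iN\xi_0\cdot x}$, so that $g_N=\psi+\bar\psi$ and $\|\psi\|_{-r}\le CN^{-r}$. Write $f_1\equiv f_2$ if $f_1-f_2=O(N^{-r})$ in every Sobolev norm. By Egorov's theorem and non-stationary phase,
$$(1-B_\pm)E^{\pm1}B_\pm\ \text{is smoothing},\qquad(1-B_\pm)E^{\pm1}\psi\equiv0,\qquad B_\pm^*g_N\equiv B_\pm^*P(0)g_N\equiv0.\tag{3.5}$$

**Summation along the ray.** Let $D=B_+E$. By (3.3), (3.4) and Egorov's theorem, for $s\ge0$ the operator $(D^{n_1})^*(1-\Delta)^{-s}D^{n_1}$ has principal symbol at most $|\xi|^{-2s}/16$. Gårding's inequality gives
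$$\|D^{n_1}\phi\|_{-s}^2\le\tfrac19\|\phi\|_{-s}^2+C_s\|\phi\|_{-s-1}^2 .$$
Let $\Pi$ project onto the Fourier modes above a large threshold, which depends on $r$ but not on $N$. Then $W=D^{n_1}\Pi$ has norm at most $1/2$ on both $L^2$ and $H^{-r}$. Set
$$\Psi_+=\sum_{i=0}^{n_1-1}D^i\sum_{n\ge0}W^n\psi .$$
We have $\|\Psi_+\|_0\le C$ and $\|\Psi_+\|_{-r}\le CN^{-r}$. Since $1-\Pi$ is smoothing,
$$(1-D)\Psi_+=\psi-D^{n_1}(1-\Pi)\sum_{n\ge0}W^n\psi\equiv\psi .$$
Construct $\Psi_-$ in the same way from $B_-E^{-1}$. Then
$$\Psi_\pm\equiv\psi+B_\pm E^{\pm1}\Psi_\pm.\tag{3.6}$$
Applying $(1-B_\pm)E^{\pm1}$ to (3.6) and using (3.5), we find $(1-B_\pm)E^{\pm1}\Psi_\pm\equiv0$. So $\Psi_\pm\equiv\psi+E^{\pm1}\Psi_\pm$. Consequently $\Psi_0=\Psi_++\Psi_--\psi$ satisfies $E\Psi_0\equiv\Psi_0$.

Choose $\chi\in C_c^\infty(\mathbb R)$ with $\sum_n\chi(\cdot+2\pi n)=1$, and put
$$\Psi(t)=\sum_{n\in\mathbb Z}\chi(\omega t+2\pi n)\,E(t+nT)\Psi_0 .$$
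This function is periodic. On bounded time intervals, $\Psi(t)\equiv E(t)\Psi_0$, and the same holds for all time derivatives. This proves (3.1), and hence the last bound in (3.2).

By (3.5) and (3.6),
$$Z(0)=\langle\psi,g_N\rangle+O(N^{-r}),\qquad Z''(0)=-\langle\psi,P(0)g_N\rangle+O(N^{2-r}).$$
The rest of (3.2) follows, with $c_0=|\xi_0|^2\int a(0,x)b^2dx$. $\square$

For $d>2$, we regard $\Psi$ and $g_N$ as independent of $x_3,\dots,x_d$. From now on, $\vartheta\in C_c^\infty(-1,1)$ is a fixed even function with $\int\vartheta=1$.

### 3.2 Proof of Theorem′

The assertions about $\mathcal A(I)$ were proved in sect. 2.

(i) Take $Q=(1-\Delta)^s$ in (3.3). At a point of $\mathcal O_+$, the resulting symbol is at least $ce^{cn}|\xi|^{2s}$, with $c>0$ independent of $n$. For fixed $n$, the solution with data $(\phi,-iH(0)\phi)$ differs from $E^n\phi$ at time $nT$ by a smoothing operator applied to $\phi$. Testing on high frequency wave packets at that point shows that the norms of the powers of the period map grow exponentially.

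(ii) We use Baire's theorem, in the spirit of Hörmander's non-solvability argument [H]. Cover $I$ by finitely many intervals $I_0$ from Proposition 3.1. For $R_0\in\mathbb N$, let
$$\mathcal Z=\{f\in C^\infty(\mathbb T^{1+d}):\ f=L_\omega w\text{ for some }\omega\in I_0,\ \|w\|_1\le R_0\}.$$
This set is closed, by weak compactness. If $f=L_\omega w\in\mathcal Z$, then
$$|\langle\Psi,f\rangle|=|\langle L_\omega\Psi,w\rangle|\le CN^{-r}.\tag{3.7}$$
The integration by parts is justified by mollifying $w$, since the commutators of $L_\omega$ with the mollifiers are uniformly bounded from $H^1$ to $L^2$.

Given $f_0\in C^\infty$ and $s\in\mathbb N$, take $r>2s+3$ and set
$$f_N=f_0+N^{3-r}\vartheta(N^2\varphi)g_N(x).$$
Then $f_N\to f_0$ in $C^s$. By (3.1), $\langle\Psi,f_0\rangle=O(N^{-r})$. By (3.2), it follows that $|\langle\Psi,f_N\rangle|\ge cN^{1-r}$ for all $\omega\in I_0$ and large $N$. Thus $f_N\notin\mathcal Z$, and $\mathcal Z$ is nowhere dense.

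For $f$ outside the countable union of these sets, (1.4) has no $T$-periodic solution of finite energy for any $\omega\in I$. If some solution were bounded in $H^1\times L^2$ for $t\ge0$, a weak limit of the Cesàro means of its data at the times $nT$ would be a fixed point of the affine period map. This is a contradiction. $\square$

## 4. The first step – locating the small solutions

Put
$$\sigma=2\tau+d+3,\qquad S=100\sigma,\qquad\kappa=\omega^2-m .$$
We use $\kappa$ and $\omega$ interchangeably as parameters. Call $(A,F)$ *admissible* if both functions vanish to infinite order at $u=v=0$ and have $C^S$ norm at most $1$. In sects. 4–6, the constants $C$ and $c$ depend only on $m,\gamma,\tau,d$. In particular, they do not depend on the admissible pair.

The term $\mathcal N$ is a function of $x$ and the 2-jet of $U$, and $H^{\sigma-2}(\mathbb T^{1+d})$ is an algebra. Taylor's formula and interpolation therefore give, for $\|U\|_S\le1$,
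$$\|\mathcal N(U)\|_{\sigma-2}\le C\|U\|_\sigma^{200},\qquad\|U\|_\sigma\le\|U\|_0^{0.99}.\tag{4.1}$$

For small $\kappa>0$, let $q_\kappa(\varphi)$ be the even solution of (1.2) with frequency $\omega$ and maximum $\rho=q_\kappa(0)>0$. The usual Lyapunov–Schmidt reduction for (1.2) shows that $q_\kappa/\sqrt\kappa$ is analytic in $\kappa$ near $0$, with
$$q_\kappa=\sqrt{4\kappa/3}\,\big(\cos\varphi+O(\kappa)\big).\tag{4.2}$$
We put $q_0=0$.

The operator $L^0=m\partial_\varphi^2-\Delta+m$ has symbol $|k|^2-m(l^2-1)$. By (1.3), its kernel is spanned by $\cos\varphi$ and $\sin\varphi$, and
$$\|w\|_0\le C\|L^0w\|_{2\tau}\qquad\text{for }w\perp\ker L^0.\tag{4.3}$$

**Lemma 4.1.** *There are $\delta,\kappa_0>0$ such that the following holds for every admissible pair. Suppose that $|\kappa|\le\kappa_0$ and that $U(\omega t,x)$ solves (1.1), with $\|U\|_S\le\delta$. Then one of the following holds:*

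*(a) $\|U\|_0\le C|\kappa|^{50}$;*

*(b) $\kappa>0$ and, after a translation in $\varphi$,*
$$U=q_\kappa+w,\qquad w\perp\sin\varphi,\qquad\|w\|_0\le C\kappa^{49},\qquad\|w\|_S\le1 .$$

*Proof.* Translate $U$ so that its component in $\ker L^0$ is $\alpha\cos\varphi$ with $\alpha\ge0$. By (4.2), there is $\kappa'=\frac34\alpha^2+O(\alpha^4)$ such that $p=q_{\kappa'}$ has the same component. Then $\tilde w=U-p$ is orthogonal to $\ker L^0$, satisfies $\|\tilde w\|_S\le C\delta$, and solves
$$L^0\tilde w+\kappa\tilde w_{\varphi\varphi}+(\kappa-\kappa')p''+(U^3-p^3)+\mathcal N(U)=0 .$$

Let $X=\|\tilde w\|_0$ and $D=\alpha|\kappa-\kappa'|$. Pairing with $\cos\varphi$ bounds $D$ by the last two terms, and (4.3) then bounds $X$. Using (4.1), we obtain
$$X+D\le C(|\kappa|+\alpha^2)X^{0.99}+CX^2+C\alpha^{200}.$$
For small $\delta$, the term $CX^2$ is absorbed. Young's inequality gives
$$X+D\le C(|\kappa|+\alpha^2)^{100}.$$

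If $\alpha^2>4|\kappa|$, then $D\ge\alpha^3/4$, which contradicts this bound for small $\delta$. Hence $X+D\le C|\kappa|^{100}$.

If $\alpha\le|\kappa|^{50}$, we have (a). Otherwise $|\kappa-\kappa'|\le C|\kappa|^{50}$, so $\kappa>0$. By (4.2), $\|q_\kappa-q_{\kappa'}\|_S\le C\kappa^{49}$, and we have (b). $\square$

**Lemma 4.2.** *For large $j$, and for $\kappa$ outside a subset of $\{2^{-j-1}\le|\kappa|\le2^{-j}\}$ of measure at most $C4^{-j}$, alternative (a) implies $U=0$.*

*Proof.* Remove those $\kappa$ for which
$$\big|(m+\kappa)l^2-|k|^2-m\big|<4^{-j}(1+|l|+|k|)^{-d-2}$$
for some $(l,k)$. For large $j$ this requires $l\neq0$, so the measure removed is at most $C4^{-j}$. For the remaining $\kappa$, the equation and (4.1) give
$$\|U\|_0\le C4^j\|U^3+\mathcal N(U)\|_{d+2}\le C4^j\|U\|_0^2 .$$
Since $\|U\|_0\le C2^{-50j}$, we get $U=0$. $\square$

## 5. The $\omega$ estimates

### 5.1 The choice of $A$

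The map $(\kappa,\varphi)\mapsto(u,v)=(q_\kappa(\varphi),\omega q_\kappa'(\varphi))$ gives smooth coordinates on a punctured neighborhood of the origin. In these coordinates, $v\mapsto-v$ is $\varphi\mapsto-\varphi$.

Let $D_j=(2^{-j-1},2^{-j})$. Choose a closed interval $I_j\subset D_j$ with $\operatorname{meas}(D_j\setminus I_j)\le4^{-j}$, and $\chi_j\in C_c^\infty(D_j)$ equal to $1$ on $I_j$. By Proposition 2.1, there is $a_j\in\mathcal A([\sqrt m,\sqrt{m+1}])$, even in $\varphi$, so close to $1$ that
$$A_j(x,u,v)=\chi_j(\kappa)\big(a_j(\varphi,x_1,x_2)-1\big)\qquad\text{satisfies}\qquad\|A_j\|_{C^j}\le2^{-j}.$$
Put $A=\sum_{j\ge j_0}A_j$, with $j_0\ge S$ large. The series converges in $C^\infty$, and each term vanishes near $u=v=0$. So $A$ vanishes there to infinite order.

For $\kappa\in I_j$ and $F=0$, the linearization of (1.1) at $q_\kappa$ is
$$L_\omega=\omega^2\partial_\varphi^2-\operatorname{div}(a_j\nabla)+m+3q_\kappa^2.\tag{5.1}$$
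The other terms containing $A$ do not contribute, since $\nabla q_\kappa=0$.

### 5.2 Variation of the eigenvalues

Although $L_\omega$ is not solvable in $C^\infty$, its truncations have polynomially bounded inverses for most $\omega$. We prove this by eigenvalue variation, as in [BB1].

**Lemma 5.1.** *For large $j$, there is a set $\mathcal B_j\subset I_j$ of measure at most $C4^{-j}$ with the following property. If $\kappa\in I_j\setminus\mathcal B_j$, $w\perp\sin\varphi$ and $\|w\|_S\le1$, then*
$$\|w\|_0^{1.02}\le C4^j\big(\|L_\omega w\|_0+\|w\|_0^2\big).\tag{5.2}$$

*Proof.* The operator (5.1) preserves the functions independent of $x$, and also the functions of zero mean in $x$. We treat the two subspaces separately.

On the first, $L_\omega=L^0+\kappa\partial_\varphi^2+3q_\kappa^2$. The perturbation of $L^0$ is $O(\kappa)$ from $H^2$ to $L^2$, and $L^0$ is invertible between these spaces off its kernel. By (4.2),
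$$\langle L_\omega\cos\varphi,\cos\varphi\rangle=\big(2\kappa+O(\kappa^2)\big)\|\cos\varphi\|_0^2 .$$
Taking the Schur complement gives
$$\|w\|_0\le C\kappa^{-1}\|L_\omega w\|_0\qquad\text{for }w=w(\varphi)\perp\sin\varphi.\tag{5.3}$$

On the second subspace, let $M_K(\kappa)$ be the compression of $\omega^{-2}L_\omega$ to the modes with $k\ne0$ and $|l|+|k|\le K$. This is an analytic family of Hermitian matrices of size at most $CK^{d+1}$. By Rellich's theorem, its eigenvalues $e(\kappa)$ and unit eigenvectors $\phi(\kappa)$ can be chosen analytic. Since $\partial_\kappa q_\kappa^2$ is bounded,
$$e'\le-c\|\nabla\phi\|_0^2+C .$$
Fix $R$ such that $-cR^2+C\le-1$.

We claim that there is $e_0>0$, independent of $j$ and $K$, such that $|e|\le e_0$ implies $\|\nabla\phi\|_0\ge R$. Suppose that $\|\nabla\phi\|_0<R$. Let $\Pi$ project onto the modes $0<|k|\le4R$, so that $\|(1-\Pi)\phi\|_0\le1/4$. Since $m$ is irrational, $|k|^2+m-\omega^2l^2$ is bounded away from zero on these modes, uniformly in $l$ and in small $\kappa$. Apply $\Pi$ to the eigenvalue equation. Using $\|a_j-1\|_\infty\le2^{-j}$, we get
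$$\|\Pi\phi\|_0\le C\big(|e|+2^{-j}\big).$$
For small $e_0$ and large $j$, this contradicts $\|\phi\|_0=1$. The claim follows.

Thus $e'\le-1$ whenever $|e|\le e_0$. For $\eta\le e_0$, each eigenvalue therefore lies in $[-\eta,\eta]$ on a set of measure at most $2\eta$. Remove these sets with $\eta=4^{-j}K^{-d-3}$, for all eigenvalues and all integers $K\ge1$. Their union $\mathcal B_j$ has measure at most $C4^{-j}$.

For $\kappa\notin\mathcal B_j$, split $w$ at frequency $K$. The high frequency part has $H^2$ norm at most $CK^{2-S}$. Together with (5.3), this gives
$$\|w\|_0\le C4^jK^{d+3}\big(\|L_\omega w\|_0+K^{2-S}\big).$$
If $w\ne0$, take $K=\lceil\|w\|_0^{-2/(S-2)}\rceil$. Since $S-2\ge100(d+3)$, we obtain (5.2). $\square$

## 6. Proof of the Theorem

**The choice of $F$.** Apply Proposition 3.1 to the operator (5.1) at every point of $I_j$. By compactness, there are finitely many disjoint closed intervals $I_{j,i}\subset I_j$, on each of which its conclusion holds, such that
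$$\operatorname{meas}\Big(I_j\setminus\bigcup_iI_{j,i}\Big)\le4^{-j}.$$
Choose disjoint open intervals $\tilde I_{j,i}$ with $I_{j,i}\subset\tilde I_{j,i}\subset D_j$. The amplitude $\rho(\kappa)$ is increasing. Let $\chi_{j,i}\in C_c^\infty(\rho(\tilde I_{j,i}))$ equal $1$ near $\rho(I_{j,i})$, and put
$$F_{j,i}(x,u,v)=\nu\,\chi_{j,i}(u)\,\vartheta(N^2v)\,g_N(x),\qquad\nu=N^{-r},\quad r=2j+100 .$$
Here $g_N$ is the function associated with $I_{j,i}$, and $N=N_{j,i}$ will be large. Constants $C'$ may depend on $(j,i)$, but not on $N$ or on $\kappa\in I_{j,i}$.

For large $N$, the following properties hold.

1. The support of $F_{j,i}$ lies in the annulus $\{\kappa\in\tilde I_{j,i}\}$.
2. A Duffing orbit with $\kappa\in I_{j,i}$ meets this support only for $|t|\le C'N^{-2}$ modulo $T$, and $\chi_{j,i}=1$ near these points.
3. $\sum_i\|F_{j,i}\|_{C^j}\le2^{-j}$, because $\|F_{j,i}\|_{C^j}\le C'N^{2j-r}$.

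Let $F=\sum_{j\ge j_0}\sum_iF_{j,i}$. The pair $(A,F)$ is smooth, even in $v$ and admissible. It tends to $0$ in $C^\infty$ as $j_0\to\infty$. All this remains true when the $N_{j,i}$ are increased.

We show that, if $j_0$ and then each $N_{j,i}$ are large enough, alternative (b) of Lemma 4.1 cannot occur for $\kappa\in I_{j,i}\setminus\mathcal B_j$.

**The size of the correction.** Suppose that $U=q_\kappa+w$ is as in (b), and write $q(t)=q_\kappa(\omega t)$. By property 1, $F=F_{j,i}$ near this orbit. Taylor expansion of (1.1) at $q$ gives
$$L_\omega w+\nu f+\mathcal E=0,\tag{6.1}$$
where
$$f=-\partial_t\big[N^2\vartheta'(N^2\dot q(t))\big]\,g_N(x)$$
near $t=0$, and $f=0$ during the rest of the period. Thus $\|f\|_0\le C'N^4$. The error satisfies
$$\|\mathcal E\|_0\le C\|w\|_\sigma^2+C'\nu N^6\|w\|_\sigma.\tag{6.2}$$
The first term bounds the quadratic remainder, and uses only admissibility. The second bounds the linearization of $F_u-\partial_tF_v$ at $q$, whose coefficients involve at most three derivatives of $F_{j,i}$.

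Let $X=\|w\|_0$. By (4.1), (5.2), (6.1) and (6.2),
$$X^{1.02}\le C4^jX^{1.98}+C'\nu N^6 .$$
Since $X\le C2^{-49j}$, the first term on the right is absorbed if $j_0$ is large. Also $\nu N^6\le\nu^{0.94}$, since $r\ge100$. Hence, for large $N$,
$$X^{1.02}\le\nu^{0.93},\qquad\|w\|_\sigma\le\nu^{0.9},\qquad\|\mathcal E\|_0\le C'\nu^{1.8}.$$

**The obstruction.** Pair (6.1) with the quasimode $\Psi$ of Proposition 3.1, taken with the same $N$ and $r$. By (3.1),
$$\nu|\langle\Psi,f\rangle|\le\|L_\omega\Psi\|_0\|w\|_0+\|\Psi\|_0\|\mathcal E\|_0\le C'\nu^{1.8}.\tag{6.3}$$

On the other hand, up to a normalizing factor, $\langle\Psi,f\rangle$ equals
$$\mathcal I=\int_{|t|\le C'N^{-2}}N^2\vartheta'(N^2\dot q(t))\,Z'(t)\,dt .$$
By (3.2), $Z'(t)=Z'(0)+tZ''(0)+O(N^3t^2)$. The constant term contributes nothing, because $\vartheta'(N^2\dot q(t))$ is odd in $t$. The remainder contributes $O(N^{-1})$. For the middle term, use $\dot q(t)=-(m\rho+\rho^3)t+O(t^3)$ and $\int s\,\vartheta'(s)\,ds=-1$. This gives
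$$\mathcal I=-\frac{c_0}{(m\rho+\rho^3)^2}+O(N^{-1}),$$
uniformly for $\kappa\in I_{j,i}$. For large $N$, this contradicts (6.3). The threshold for $N_{j,i}$ does not depend on the other terms of $F$, so all these choices can be made together.

**The measure.** By Lemmas 4.1 and 4.2 and the preceding argument, a non-zero solution with $\|U\|_S\le\delta$ and $2^{-j-1}<|\kappa|<2^{-j}$, $j\ge j_0$, can exist only if $\kappa$ lies in the exceptional set of Lemma 4.2, in $\mathcal B_j$, or in $D_j\setminus\bigcup_iI_{j,i}$. These sets have total measure at most $C4^{-j}$. Summing over $2^{-j}\le C\varepsilon$ and returning to $\omega=\sqrt{m+\kappa}$ proves the Theorem. $\square$
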